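# Uniform approximation of $|x|^\alpha$ and of piecewise analytic functions by rational functions of arbitrary type

Claude

*Autonomous unpublished manuscript*

In 1914 and 1938, S. Bernstein [1, 2] determined how fast polynomials can approach $|x|^\alpha$. Let $E_{m,n}(f)$ be the error of best uniform approximation of $f$ on $[-1,1]$ by rational functions of type $(m,n)$, that is, by ratios of real polynomials of degrees at most $m$ and $n$. If $\alpha>0$ is not an even integer, Bernstein's theorem says that $E_{m,0}(|x|^\alpha)\sim\mu(\alpha)m^{-\alpha}$, with a constant for which no closed form is known. After the work of Newman [9], Gonchar [5], Ganelius [4] and others, Stahl [12] proved that
$$E_{n,n}(|x|^\alpha)\sim 2^{2+\alpha}|\sin(\pi\alpha/2)|\,e^{-\pi\sqrt{\alpha n}}.\tag{1}$$

Eremenko and Yuditskii [3] set these two results side by side when they found the polynomial counterpart of Zolotarev's theorem on $\operatorname{sgn}x$. The two results describe one edge and the diagonal of the Walsh table $(E_{m,n})$ of a single function. Here we treat the rest of this table. We also show that away from the diagonal an explicit formula holds for every function with power singularities.

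Saff and Stahl [11] studied the best approximants of $|x|^\alpha$ along rays of the table, in particular their zeros, poles and extreme points. Approximants with $m-n$ of order $\sqrt n$ are used in numerical analysis [7]. For piecewise analytic functions, Vyacheslavov [16] obtained estimates on the diagonal. Pushnitski and Yafaev [10] found asymptotics for several logarithmic singularities, in the BMO norm. We know of no formula as precise as (1) for a general piecewise analytic function when both degrees grow, nor even for $|x|$ unless $m-n=o(\sqrt n)$.

We say that a continuous real function $f$ on $[-1,1]$ has *power singularities* if, on each side of each point $x_*$, it is locally the sum of an absolutely convergent series $\sum a_j|x-x_*|^{\eta_j}$ with $0=\eta_0<\eta_1<\dots\to\infty$. All continuous piecewise analytic and piecewise algebraic functions are of this kind. Such series admit analytic changes of variable and multiplication, and they can be inverted when $a_0\ne0$.

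Put $F(\theta)=f(\cos\theta)$, and let $S\subset\mathbf R/2\pi\mathbf Z$ be the finite set where $F$ is not analytic. For $\vartheta\in S$ write
$$F(\vartheta\pm y)=\sum a_j^\pm y^{\eta_j},\qquad y>0 .$$
The numbers $|a_j^+-e^{i\pi\eta_j}a_j^-|$ do not all vanish. Let $c_\vartheta$ be the first nonzero one, and let $\alpha_\vartheta>0$ be the corresponding exponent.

**Theorem 1** *Let $f$ have power singularities, let $S\neq\emptyset$, and define $\alpha$ by $2/\alpha=\sum_{\vartheta\in S}1/\alpha_\vartheta$. If $n\to\infty$, $(m-n)/\sqrt n\to+\infty$ and $\log m=o(n^{1/4})$, then*
$$E_{m,n}(f)\sim 2e^{-\pi\sqrt{\alpha n}}\prod_{\vartheta\in S}\left(\frac{4c_\vartheta^{1/\alpha_\vartheta}\sqrt{\alpha n}}{e\,(m-n)}\right)^{\alpha/2}.\tag{2}$$
*If $f$ does not vanish at its singular points, then $E_{n,m}(f)$ has the same asymptotics.*

*Remark.* All rays $m/n\to\mathrm{const}>1$ are covered. For a broken line whose slope jumps by $d_1,\dots,d_J$ at the points $x_1,\dots,x_J$, we get
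$$E_{m,n}(f)\sim\frac{8\sqrt{n/J}}{e\,(m-n)}\,e^{-\pi\sqrt{n/J}}\prod_{j=1}^J\left(|d_j|\sqrt{1-x_j^2}\right)^{1/J}.$$
In polynomial approximation only the largest of the numbers $|d_j|\sqrt{1-x_j^2}$ matters, by results of Bernstein and Nikolskii [13, Ch. VII]. Free poles replace this maximum by the geometric mean.

For $|x|^\alpha$ no relation between $m$ and $n$ is needed. Let
$$\psi(\kappa)=\frac{e^{-\kappa\operatorname{arccot}\kappa}}{\sqrt{1+\kappa^2}},\qquad\kappa\ge0 .$$

**Theorem 2** *Suppose that $\alpha>0$ is not an even integer. Then, uniformly as $N=\min(m,n)\to\infty$,*
$$E_{m,n}(|x|^\alpha)\sim 2^{2+\alpha}\left|\sin\frac{\pi\alpha}2\right|\,\psi\!\left(\frac{|m-n|}{2\sqrt{\alpha N}}\right)^{\alpha}e^{-\pi\sqrt{\alpha N}}.\tag{3}$$

Thus the table is asymptotically symmetric. The case $m=n$ is Stahl's formula (1), which we do not use. Since $\kappa\psi(\kappa)$ increases strictly to $1/e$, formula (3) also shows that the condition $(m-n)/\sqrt n\to\infty$ in Theorem 1 cannot be weakened.

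It remains to describe the rows and the columns.

**Theorem 3** *For $\alpha$ as in Theorem 2 and every $n\geq0$, the limits*
$$\mu_n(\alpha)=\lim_{m\to\infty}m^\alpha E_{m,n}(|x|^\alpha),\qquad \mu^*_n(\alpha)=\lim_{m\to\infty}m^\alpha E_{n,m}(|x|^\alpha)$$
*exist and are finite and positive. As $n\to\infty$,*
$$\mu_n(\alpha)\sim\mu_n^*(\alpha)\sim4\left|\sin\frac{\pi\alpha}{2}\right|\left(\frac{4\sqrt{\alpha n}}e\right)^{\alpha}e^{-\pi\sqrt{\alpha n}}.$$

Bernstein's constant is $\mu_0(\alpha)$. We do not evaluate it.

The proofs rest on one construction on the unit circle. Fix $\gamma\ge\alpha>0$ and put $\delta=\gamma-\alpha$. Let $\Lambda\to\infty$, and let the real number $k$ depend on $\Lambda$ so that $\kappa=\pi k/\Lambda$ is bounded below by a positive constant. Put
$$b=(1+\kappa^2)^{-1/2},\quad x_0=be^{-\Lambda/\alpha},\quad \mathcal E=2^{\gamma+1}\pi x_0^\alpha,\quad \Phi(z)=\int_0^1\frac{t^k(1-t)^\gamma}{1-tz}\,dt .$$
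For $z=e^{i\theta}$, $0\le\theta\le\pi$, we write $x=\sin(\theta/2)$ and $y=b^{-1}\tan(\theta/2)$. The letters $c,C$ denote positive constants.

**Theorem 4** *For each sign there is a function $\Phi_\pm(z)=\sum_{i=1}^{n_\pm}A_i/(1-t_iz)$ with $A_i>0$, $0<t_i<1$ and*
$$n_\pm=\frac1{2\pi^2\alpha}\left(\Lambda+\alpha\log\frac{2\psi(\kappa)}b\right)^2+o(\Lambda),\tag{4}$$
*such that the errors $D_\pm=\Phi-\Phi_\pm$ have the following properties.*

*(i) On the circle, $|D_+|\le(1+o(1))\,\mathcal E(x+x_0)^\delta\min(1,b/x)$. For $x\le\Lambda x_0$ the factor $1+o(1)$ can be replaced by $o(1)$.*

*(ii) On the circle, $|D_-|\le\mathcal Eb^\delta\exp(C\Lambda^{1/4})$. For every fixed $K$ we have $|D_-|\ge(1-o(1))\,\mathcal Ex^\delta$ when $y\le K$.*

*(iii) $D_-$ has no zeros for $0\le\theta<\pi$. The branch of $\arg D_-$ that vanishes at $\theta=0$ is $o(\Lambda)$ for $x\le\Lambda x_0$, and it equals $2\pi n_-+O(\Lambda/y)+o(\Lambda)$ for $y>0$.*

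*(iv) For every $\eta>0$ there is $c>0$ such that $t^{k/2}(1-t)^\eta|D_\pm(t)|\le\mathcal Ee^{-c\Lambda}$ for $0<t<1$.*

A change of $o(\sqrt n)$ in the degrees does not affect (2) or (3). We spend this freedom at the two ends of the cluster of poles, so that sharp estimates are needed only in its middle.

Several tools are classical. Interpolation of Markov functions through orthogonal polynomials is due to Gonchar and López [6]. Nodes whose density is linear on the logarithmic scale occur in [4]. For discretization of potentials see [14]. Taking the real part of a nearly circular error curve is the idea of the Carathéodory–Fejér method [15].

*Proof of Theorem 4.* We treat both signs together and write $n,D$ for $n_\pm,D_\pm$. Note that $b$ stays away from $1$. The substitution $t=(1-bs)/(1+bs)$, $z=(1-b\zeta)/(1+b\zeta)$ gives
$$\Phi(z)=(2b)^\gamma(1+b\zeta)\int_0^{1/b}\frac{d\sigma(s)}{s+\zeta},\qquad d\sigma=\frac{s^\gamma e^{-V}ds}{(1+bs)^{\gamma+1}},\quad V=k\log\frac{1+bs}{1-bs}.$$
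The point $z=e^{i\theta}$ corresponds to $\zeta=-iy$. Throughout this proof $u=\log s$, and $\zeta$ lies in the sector $\Sigma=\{|\arg\zeta|\le3\pi/4\}$.

Let $\omega$ be a polynomial of degree $2n$ that is positive on $[0,\infty)$. Let $Q$ be the orthogonal polynomial of degree $n$ for $d\sigma/\omega$. We define $\Phi_\pm$ by applying the $n$-point Gauss quadrature for $d\sigma/\omega$ to the function $\omega(s)/(s+\zeta)$. It has the required form. The quadrature is exact in degrees below $2n$, and its nodes are the zeros of $Q$. Therefore
$$D(z)=(2b)^\gamma(1+b\zeta)\,\omega(-\zeta)J(\zeta),\qquad J(\zeta)=\int\frac{Q(s)P(s)}{Q(-\zeta)P(-\zeta)}\frac{d\sigma(s)}{\omega(s)(s+\zeta)},\tag{5}$$
for every polynomial $P$ of degree at most $n$ with $P(-\zeta)\ne0$. Put
$$\|P\|^2=\int\left|\frac{P(s)}{P(-\zeta)}\right|^2\frac{d\sigma(s)}{\omega(s)|s+\zeta|},\qquad\varphi=\frac12\arg\zeta .$$
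Then
$$\|Q\|^2\cos\varphi\le|J(\zeta)|\le\|P\|^2/\cos\varphi.\tag{6}$$
For the first inequality, take $P=Q$ in (5) and note that $\arg(s+\zeta)$ lies between $0$ and $2\varphi$. The second follows from the first and $|J|\le\|Q\|\,\|P\|$.

We now construct a measure whose discretizations will give $\omega$ and $P$. Let
$$\Gamma(u)=\frac2{\pi^2}\log\left|\coth\frac u2\right|,\qquad \phi(u)=\frac{\sqrt{1-e^{2u}}}{1-b^2e^{2u}}\ \ (u<0),\qquad\phi(u)=0\ \ (u\ge0).$$
The kernel $\Gamma$ is positive and even, has integral $1$, and decays like $e^{-|u|}$. The function $\phi$ is bounded and equals $1+O(e^{2u})$. For $\Theta=\Gamma*\phi$, partial fractions give
$$\frac{d\Theta}{ds}=\frac4{\pi^2}\,\mathrm{p.v.}\!\int_0^1\frac{\sqrt{1-t^2}\,dt}{(t^2-s^2)(1-b^2t^2)}=\frac2\pi\,\frac{s^{-1}\sqrt{(s^2-1)_+}-\sqrt{1-b^2}}{1-b^2s^2}.$$
Since $\Theta(-\infty)=1$ and $\pi kb=\Lambda\sqrt{1-b^2}$, it follows that
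$$\Lambda\Theta+V=\Lambda+\frac{2\Lambda}\pi\int_0^{u_+}\frac{\sqrt{e^{2v}-1}}{1-b^2e^{2v}}\,dv,\qquad s<1/b.\tag{7}$$
Taking $\sqrt{1-e^{2u}}$ as a new variable, we also find
$$\int_{-\infty}^0(\phi-1)\,du=\log2-\kappa\operatorname{arccot}\kappa=\log\frac{2\psi(\kappa)}b.\tag{8}$$

Put $M=\Lambda^{1/4}$. Let $\ell(u)$ equal $\pm2M$ outside $(-\Lambda/\alpha+3M^2,-3M^2)$, vanish on $[-\Lambda/\alpha+4M^2,-4M^2]$, and interpolate linearly on the two remaining intervals. The sign is that of $\Phi_\pm$. Put $\lambda(u)=\Lambda+\alpha u+\ell(u)$ and
$$d\nu(s)=\pi^{-2}\lambda(u)\phi(u)\,du,\qquad a:=e^{-A}\le s\le1 .$$
We choose $A$ so that $\lambda(-A)=M+O(1)$ and the mass of $\nu$ is an integer, which we call $n+1$. Then $\alpha A=\Lambda+(\pm2-1)M+O(1)$, and (8) gives (4) with remainder $O(M^3)$.

Define
$$U(u)=2\int\log\left|\frac{t+s}{t-s}\right|d\nu(t)=\Gamma*(\lambda\phi\mathbf 1_{u>-A}),\qquad W=U+V-\Lambda-\alpha u .$$
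We claim that
$$\begin{aligned}&W=\ell+o(1)&&\text{on }[-A+M^2,-M^2],\\ &c|\ell|-C\le\pm W\le CM&&\text{on }[-A,0],\\ &W\ge W_0+\alpha(-A-u)_++(\delta+2)u_+&&\text{off }[-A,0],\end{aligned}\tag{9}$$
where $W_0=cM$ for the upper sign and $W_0=-CM$ for the lower sign.

Indeed, $\Gamma$ reproduces linear functions and $|\ell'|\le2/M$. Hence
$$\Gamma*((\alpha u+\ell)\phi)=\alpha\min(u,0)+\ell\Theta+O(1),$$
and for $u\le-M^2$ this is $\alpha u+\ell+o(1)$. For $u\ge-A$ the omitted part $\Gamma*(\lambda\phi\mathbf 1_{u<-A})$ lies between $-C$ and $M/2+C$, and for $u\ge-A+M^2$ it is $o(1)$. Also $c\le\Theta\le C$ for $u\le1$, and $\Theta=1+O(e^u)$. Together with (7), this gives the first two lines of (9). For $u<-A$ the third line follows from $U+V\ge0$. For $u>0$ it follows from $W\ge\ell\Theta-\alpha u+c\Lambda u^{3/2}-C$.

Next we discretize $\nu$. Write $\nu(s)=\nu([0,s])$. If $g$ is a fixed bounded periodic function with mean zero, then
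$$\sup_I\left|\int_Ig(\nu(e^u))\,du\right|\to0,\tag{10}$$
where $I$ runs over the subintervals of $[-A,0]$. To see this, fix $\eta>0$. The supremum and the variation of $1/(\lambda\phi)$ on $[-A,-\eta]$ are $O(1/M)$. Integrate by parts there, and then let $\eta\to0$.

The function
$$h(z)=\exp\int\log(t-z)\,d\nu(t)$$
is analytic off $[a,1]$, because the mass of $\nu$ is an integer. Fix $j\in\{1,2\}$ and real numbers $\rho,\rho'$ with integer sum, and put $d=j(n+1)+\rho+\rho'$. Let $\Omega(z)=\prod_1^d(s_i-z)$. Here the points $s_i\in[a,1]$ are chosen so that, for $a\le t<1$, the number of $s_i\le t$ is the integer in $[0,d]$ nearest to $j\nu(t)+\rho$. Let $\Delta(t)$ be $j\nu(t)+\rho$ minus this number. Integration by parts gives
$$\Omega(z)=h(z)^j(a-z)^\rho(1-z)^{\rho'}\exp\int_a^1\frac{\Delta(t)\,dt}{t-z}.\tag{11}$$

The function $\Delta$ is bounded. It is a periodic function of $\nu(t)$ with mean zero, except on two end intervals of logarithmic length $o(1)$. By (10), the integrals of $\Delta(t)\,dt/t$ over intervals are bounded by some $\varepsilon\to0$. For $-z\in\Sigma$ the function $t/(t-z)$ has uniformly bounded variation. So *the last factor in (11) is $1+o(1)$ for $-z\in\Sigma$*.

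On the positive ray we have
$$|\Omega(s)|\le\Lambda^C|h(s)|^j(s+a)^\rho(s+1)^{\rho'}.\tag{12}$$
Indeed, $|\Omega(s)|\le|\Omega(z)|$ for $z=se^{i/\Lambda}$. At this point the integral in (11) is $O(\log\Lambda)$. Also $\log|h(z)/h(s)|=O(1)$, because the density of $\nu$ in the variable $u$ is $O(\Lambda)$.

We make two choices of $(j,\rho,\rho')$. For $(1,-\frac12,-\frac12)$ we put $P=\Omega$. For $(2,\delta-\frac12,-\delta-\frac32)$ we put $\omega(z)=\Omega(-z)$. The degrees are $n$ and $2n$. For $P$ we need the sharper formula
$$|P(s)|=(2+o(1))\frac{|h(s)\sin\pi\nu(s)|}{\sqrt{(s-a)(1-s)}},\qquad -A+1\le u\le-1.\tag{13}$$
Here $\Delta=\{\nu\}-\frac12$, where braces denote the fractional part. In the principal value of the integral in (11), the range $|\log(t/s)|>\eta$ contributes $O(\varepsilon/\eta)$. In the remaining range $\log(\lambda\phi)$ is uniformly Lipschitz, so
$$\frac{dt}{t-s}=\frac{d\nu(t)}{\nu(t)-\nu(s)}+O(1)\frac{dt}t .$$
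The Fourier series of the fractional part gives
$$\mathrm{p.v.}\int_{-\infty}^\infty\frac{\{\xi\}-1/2}{\xi-\xi_0}\,d\xi=\log|2\sin\pi\xi_0| .$$
Thus our integral equals $\log|2\sin\pi\nu(s)|+O(\varepsilon/\eta+\eta+1/(\eta M))$. Letting $\eta\to0$ slowly, we obtain (13).

Now we estimate $J$. Put
$$H(\zeta)=\frac{e^\Lambda h(-\zeta)^2J(\zeta)}{2\pi\sqrt{(\zeta+a)(\zeta+1)}},\qquad q=|(\zeta+a)(\zeta+1)|^{1/2},\qquad w(s)=\frac{e^\Lambda|h(s)|^2\sigma'(s)}{\omega(s)}.$$
The function $H$ is analytic and zero-free in $\Sigma$, and positive on the positive ray. Since $|h(s)/h(-s)|^2=e^{-U}$, formula (11) gives
$$w(s)=(1+o(1))\,e^{-W}s^\delta(s+a)^{1/2-\delta}(s+1)^{\delta+3/2}(1+bs)^{-\gamma-1}.\tag{14}$$
The ratio $Q/h$ vanishes at infinity, so by Cauchy's formula
$$\frac{Q(-\zeta)}{h(-\zeta)}=\frac1\pi\int_a^1\frac{Q(s)\sin\pi\nu(s)}{|h(s)|}\frac{ds}{s+\zeta}.$$
The Schwarz inequality turns this into a lower bound for $\|Q\|$. With (6) and (11) we obtain
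$$\frac{\pi\cos\varphi}{2I_1}\le|H(\zeta)|\le\frac{(1+o(1))I_2}{2\pi\cos\varphi},\tag{15}$$
where
$$I_1=q\int_a^1\frac{\sin^2\pi\nu(s)}{w(s)}\frac{ds}{|s+\zeta|},\qquad I_2=q\int_0^{1/b}\frac{P(s)^2w(s)}{|h(s)|^2}\frac{ds}{|s+\zeta|}.$$

Let $v$ be the point of $[-A,0]$ nearest to $\log|\zeta|$. On $[a,1]$ we have $w\asymp e^{-W}\sqrt s$ and $q\sqrt s/|s+\zeta|\le Ce^{-|u-v|/2}$. By (9), (12) and (14), the quantity $P^2w/|h|^2$ is at most $\Lambda^Ce^{-W_0}a^{-1/2}(s/a)^\alpha$ for $s<a$, and at most $\Lambda^Ce^{-W_0}s^{-2}$ for $s>1$. Therefore
$$\begin{aligned}I_1&\le C\int_{-A}^0e^{W-|u-v|/2}du,\\ I_2&\le\Lambda^C\left(\int_{-A}^0e^{-W-|u-v|/2}du+e^{-W_0-\min(|v|,\,v+A)/2}\right).\end{aligned}\tag{16}$$
In particular $\log|H|=O(M)$ in $\Sigma$. The gradient estimate for harmonic functions of $\log\zeta$ then gives $\arg H=O(M)$ for $\Re\zeta\ge0$.

Suppose first that $v$ is within $2M^2+1$ of $-A$ or of $0$. Then $|\ell(u)|=2M$ for $|u-v|\le M^2/2$. So (9), (15) and (16) imply
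$$H\to0\ \text{ for the upper sign},\qquad|H|\to\infty\ \text{ for the lower sign}.\tag{17}$$

Suppose next that $v\in[-A+2M^2,-2M^2]$. The estimates leading to (16) show that the range $u\notin[-A+M^2,-M^2]$ contributes $O(e^{CM-M^2/2})$ to $I_1$ and $I_2$. In the remaining range (13) applies, $w=(1+o(1))e^{-\ell}\sqrt s$, and $|\ell(u)-\ell(v)|\le2|u-v|/M$. Hence $e^{\ell(v)}H(\zeta)$ is bounded. For positive $\zeta$, (10) gives
$$\int_{-A}^0\frac{\sin^2\pi\nu(e^u)}{2\cosh((u-v)/2)}\,du\to\frac\pi2 .$$
Consequently $I_1\sim\frac\pi2e^{\ell(v)}$ and $I_2\sim2\pi e^{-\ell(v)}$, and both sides of (15) are $(1+o(1))e^{-\ell(v)}$. We apply Vitali's theorem to the functions $e^{\ell(v)}H(e^v\xi)$ in $\{\xi\in\Sigma:1/e<|\xi|<e\}$, along an arbitrary sequence of values of $v$. This gives, uniformly,
$$H(\zeta)=(1+o(1))e^{-\ell(v)},\qquad\Re\zeta\ge0,\quad -A+2M^2+1\le v\le-2M^2-1.\tag{18}$$

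It remains to read off the conclusions. For $\zeta=-iy$ we have $|h(\zeta)|=|h(-\zeta)|$, so (5) and (11) give
$$|D|=(1+o(1))\,\mathcal E\,|H(\zeta)|\left|\frac{b(\zeta+a)}{1+\zeta}\right|^\delta\left|\frac{1+b\zeta}{1+\zeta}\right| .$$
Here $x=|b\zeta/(1+b\zeta)|$. The first fraction is at most $\min(b,x+ab)$, and the second is at most $\min(1,b/x)$. The product of the last two factors is at least $x^\delta|1+\zeta|^{-\delta-1}$. For the upper sign $ab\le x_0$, and in the range of (18) we have $\zeta\to0$. Thus (i) and (ii) follow from (17), (18) and the bound for $\log|H|$.

The same formulas give
$$\arg D=4\int\arctan(y/t)\,d\nu(t)+O(M).$$
The integral is $O(M)$ for $y\le a$. For the lower sign this range includes $x\le\Lambda x_0$. Since $\int t\,d\nu=O(\Lambda)$, the integral also equals $\pi(n+1)/2+O(\Lambda/y)$. This proves (iii).

Finally, let $z=t=(1-bs)/(1+bs)$. By (5) and (12), $|D(t)|\le\mathcal Ee^{CM-U}$. We also have $t^k=e^{-V}$, $1-t\le2e^u$, $U\ge0$, and $U+V\ge\Lambda+\alpha u-CM$. Considering the cases $u\ge-\Lambda/(2\alpha)$ and $u<-\Lambda/(2\alpha)$ separately, we get (iv). ∎

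The lower bounds in Theorems 1 and 2 use a version of de la Vallée Poussin's argument in which oscillation is assumed only near the singular points. For a fixed finite nonempty symmetric set $S\subset\mathbf R/2\pi\mathbf Z$, put
$$\Pi(\theta)=\prod_{\vartheta\in S}\left|\sin\frac{\theta-\vartheta}2\right| .$$

**Lemma** *Fix $\delta\ge0$. Let $\Lambda\to\infty$, and let the integers $k,d$ and the numbers $E>0$, $Z$ depend on $\Lambda$. Assume that $\beta=\Lambda/k$ has a finite limit. Let $Y$ be a rational function of $\cos\theta$ of type $(d+k+o(\Lambda),d)$. Suppose that the following holds for every large fixed $K$, with constants in $O$ independent of $K$.*

*(a) On the set $\{\Pi\ge K\beta\}$, except for boundedly many intervals of length $O(1/k)$, we have $|Y|\le e^{o(\Lambda)}E\Pi^\delta$.*

*(b) The set $\{\theta\in[0,\pi]:\Pi\le K\beta\}$ contains boundedly many disjoint intervals which fill it up to measure $O(\beta/K)$. On them there is a continuous function $X$ such that*
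$$|Y-\Re(e^{ik\theta}X)|+cE\Pi^\delta<|X|,$$
*and the total increment of $\arg X$ is $\pi Z+O(\Lambda/K)$.*

*Then $d\ge Z-o(\Lambda)$.*

*Proof.* Put $j=[\Lambda/K]$ and
$$T=E\beta^\delta\left(\frac{\Pi}{(K+1/K)\beta}\right)^{2j}\cos k\theta .$$
This is a polynomial in $\cos\theta$ of degree $k+j|S|$. We count the zeros of $Y+T$ on $[0,\pi]$.

Where $\Pi\le K\beta$, we have $T=o(E\Pi^\delta)$. So on the intervals of (b), $Y+T$ has the sign of $e^{ik\theta}X$ whenever this number is real. Where $\Pi\ge(K+2/K)\beta$, the coefficient of $\cos k\theta$ in $T$ exceeds $e^{c\Lambda}E\Pi^\delta$. So there, off the exceptional intervals, $Y+T$ has the sign of $\cos k\theta$ at the extrema of $\cos k\theta$. The set between these two has measure $O(\beta/K)$ if $\beta\to0$, and otherwise it is empty for large $K$.

Hence $Y+T$ has at least $k+Z-O(\Lambda/K)$ zeros, and it is not identically zero. Its numerator has degree at most $d+k+O(\Lambda/K)$. As $K$ is arbitrary, the lemma follows. ∎

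*Proof of Theorem 1.* Put $k=m-n$, $\Lambda=\pi\sqrt{\alpha n}$ and $\beta=\Lambda/k$, so that $\beta\to0$. Let $E^*$ be the right side of (2). Fix $\tau\ne0$ and put $E=e^\tau E^*$. Define $\Lambda_\vartheta$ and $B_\vartheta$ by
$$2c_\vartheta\left(\frac{2\Lambda}{\pi k}\right)^{\alpha_\vartheta}e^{-\Lambda_\vartheta}=E,\qquad\Lambda_\vartheta+\alpha_\vartheta\log\frac2e=\Lambda+B_\vartheta .$$
Then $B_\vartheta=O(\log m)=o(\sqrt\Lambda)$ and $\sum B_\vartheta/\alpha_\vartheta=-2\tau/\alpha$.

For each $\vartheta\in S$ we apply Theorem 4 with parameters $k,\Lambda_\vartheta$ and with both exponents equal to $\alpha_\vartheta$. We mark the resulting objects by the index $\vartheta$. We have $c_\vartheta\mathcal E_\vartheta/\pi\sim E$. Since $\psi(\kappa)/b\to1/e$, formula (4) gives
$$n_\pm:=\sum_\vartheta n_{\vartheta,\pm}=\sum_\vartheta\frac{(\Lambda+B_\vartheta)^2}{2\pi^2\alpha_\vartheta}+o(\Lambda)=n-\frac{2\tau}{\pi^2\alpha}\Lambda+o(\Lambda).\tag{19}$$

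Between consecutive points of $S$, the function $F$ extends analytically to a rectangle below the real line. At $\vartheta-iy$ the two adjacent extensions differ by
$$\sum\left(a_j^+e^{-i\pi\eta_j/2}-a_j^-e^{i\pi\eta_j/2}\right)y^{\eta_j}.$$
We move the contour in the Fourier integral downwards and put $t=e^{-y}$. For a small fixed $r>0$ and all $l\geq0$, this gives
$$\hat F(l)=\sum_\vartheta e^{-il\vartheta}\int_{1-r}^1G_\vartheta(t)(1-t)^{\alpha_\vartheta}t^l\,dt+O((1-r)^l).\tag{20}$$
Here $G_\vartheta$ is a series in nonnegative powers of $1-t$, with exponents tending to infinity, which converges absolutely for $|1-t|\le r$. We have $|G_\vartheta(1)|=c_\vartheta/(2\pi)$, and the coefficients of $G_{-\vartheta}$ are conjugate to those of $G_\vartheta$. We take $r$ so small that the points $e^{i\vartheta}$ are more than $2r$ apart.

Next we replace $G_\vartheta$ by a function defined on the whole circle. Put $p=[\Lambda/\sqrt{\log(k/\Lambda)}]$. Since $\log(1/E)\sim\Lambda$, we have
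$$p=o(\Lambda),\qquad p/\Lambda^{1/4}\to\infty,\qquad(Cp/k)^p+(1-r)^k=o(E).\tag{21}$$
Let $G_\vartheta^{[p]}$ be the sum of the terms with exponents less than $p$. Its modulus is at most $C\max(1,|1-t|/r)^p$. For $|1-t|\le r$ it differs from $G_\vartheta$ by at most $C(|1-t|/r)^p$. Put
$$\mathcal G_\vartheta=\chi G^{[p]}_\vartheta,\qquad\chi=\sum_{i<p}\binom{Lp}i\xi^i(1-\xi)^{Lp-i},\qquad\xi=-\frac{(1-t)^2}{4t}.$$
On the unit circle $\xi=|1-t|^2/4$ and $0\le\chi\le\min(1,2^p(1-\xi/2)^{Lp})$. For $0<|t|\le1$ we have $|1-\chi|\le(C|1-t|)^p|t|^{-Lp}$, with $C$ depending on $L$.

We fix the integer $L$ so large that $|\mathcal G_\vartheta|\le C2^{-p}$ on the part of the circle where $|1-t|\ge r$. Then $\mathcal G_\vartheta$ is bounded on the circle and tends to $G_\vartheta(1)$ as $t\to1$, both uniformly in $p$. Moreover,
$$|\mathcal G_\vartheta(t)-G_\vartheta(t)\mathbf 1_{t>1-r}|\le C^p(1-t)^pt^{-Lp},\qquad0<t<1.\tag{22}$$

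For either sign, consider on the circle the function
$$\Psi_\vartheta(z)=\mathcal G_\vartheta(1/z)\,z^kD_{\vartheta,\pm}(z).$$
The Laurent series of $\mathcal G_\vartheta(t)$ contains no powers below $t^{-Lp}$, and it converges absolutely on the circle. So for $l\ge k+Lp$,
$$\hat\Psi_\vartheta(l)=\int_0^1\mathcal G_\vartheta(t)(1-t)^{\alpha_\vartheta}t^l\,dt-\sum_iA_{\vartheta,i}\,\mathcal G_\vartheta(t_{\vartheta,i})\,t_{\vartheta,i}^{\,l-k}.\tag{23}$$
Also $\Psi_\vartheta$ is bounded and analytic in the disc slit along $[0,1]$. The jump of $\mathcal G_\vartheta(1/z)$ at $z=t$ is at most $C^pt^{-Cp}(1-t)^{2\eta}$, for some fixed $\eta>0$. Contracting the circle to the slit and using (iv), we get
$$\sum_{l<0}|\hat\Psi_\vartheta(l)|\le C^p\int_0^1t^{k-Cp}(1-t)^{2\eta-1}|D_{\vartheta,\pm}(t)|\,dt=o(E).\tag{24}$$

Put
$$X_\pm(\theta)=2e^{-ik\theta}\sum_\vartheta\Psi_\vartheta(e^{i(\theta-\vartheta)}).$$
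The function $F-\Re(e^{ik\theta}X_\pm)$ is real and even. By (20)–(24), its Fourier coefficients with $l\ge k+Lp$ are sums of $n_\pm$ geometric progressions, up to errors whose moduli add up to $o(E)$. The ratios of these progressions are $t_{\vartheta,i}e^{-i\vartheta}$, and the sums are real by symmetry. We discard the errors and sum the progressions. The result is a rational function $R_\pm$ of $\cos\theta$, of type $(n_\pm+k+Lp,\,n_\pm)$, such that
$$F-R_\pm=\Re(e^{ik\theta}X_\pm)+o(E).\tag{25}$$

Let $\tau>0$. By (19) and (21), $R_+$ has type $(m,n)$ for large $n$. By (i), the term of $X_+$ with index $\vartheta$ has modulus at most $(1+o(1))E$ for $|\theta-\vartheta|\le\sqrt\beta$, and it is $O(E\sqrt\beta)$ elsewhere. Hence $E_{m,n}(f)\le(1+o(1))e^\tau E^*$.

Let $\tau<0$. Suppose that, along a subsequence, there are functions $R$ of type $(m,n)$ with $|F-R|\le e^\tau E$. We apply the Lemma with
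$$Y=R-R_-,\qquad X=X_-,\qquad\delta=0,\qquad d=n+n_- .$$
Condition (a) follows from (ii) and (25). Consider the component of $\{\Pi\le K\beta\}$ that contains $\vartheta$. Its ends correspond to $y\asymp K$. On it the term of $X_-$ with index $\vartheta$ equals
$$(2G_\vartheta(1)+o(1))\,e^{-ik\vartheta}D_{\vartheta,-}(e^{i(\theta-\vartheta)}),$$
and by (ii) its modulus is at least $(1-o(1))E$. The other terms are at most $C2^{-p}\exp(C\Lambda^{1/4})E=o(E)$. This gives the inequality in (b).

By (iii) and symmetry, $\arg X_-$ increases by $2\pi n_{\vartheta,-}+O(\Lambda/K)$ on each half of the component. Summing over the halves that lie in $[0,\pi]$, we obtain (b) with $Z=2n_-$. The Lemma gives $n\ge n_--o(\Lambda)$, which contradicts (19). Thus $E_{m,n}(f)\ge e^{2\tau}E^*$ for large $n$. Letting $\tau\to0$ from both sides proves (2).

Now suppose that $f$ does not vanish at its singular points. Then it has finitely many zeros on $[-1,1]$. Let $P_0$ be a polynomial with exactly these zeros, counted with multiplicity. The function $g=P_0/f$ has power singularities and no zeros. Its exponents $\alpha_\vartheta$ are those of $f$. Its constants are $v_\vartheta c_\vartheta$, where $v_\vartheta$ is the value of $|P_0|/f^2$ at $\cos\vartheta$.

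Repeat the construction for $g$, keeping the same $\Lambda_\vartheta$. The error near $\vartheta$ is then multiplied by $v_\vartheta$. This factor cancels in
$$f-\frac{P_0}R=\frac{P_0\,(R-g)}{gR}.$$
For $\tau>0$ the function $P_0/R_+$ has type $(n,m)$, and it gives the upper bound. For $\tau<0$, suppose that $\tilde R$ has type $(n,m)$ and $|f-\tilde R|\le e^\tau E$. Then $R=P_0/\tilde R$ has type $(m+O(1),n)$. It satisfies $|g-R|\le(e^\tau+o(1))v_\vartheta E$ for $|\theta-\vartheta|\le\sqrt\beta$. It also satisfies $|g-R|\le k^CE$ at distance at least $1/k$ from the zeros of $F$. The Lemma gives the same contradiction as before. ∎

*Proof of Theorem 2.* Let $E^*$ be the right side of (3). It suffices to consider sequences along which $m-n$ has constant sign and $\kappa_0=|m-n|/(2\sqrt{\alpha N})$ has a limit in $[0,\infty]$. The case of limit zero follows from the others. Indeed, for fixed small $\eta>0$ and $j=[\eta\sqrt N]$ we then have
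$$E_{N+2j,N+j}\le E_{m,n}\le E_{N,N-j},$$
and by (3) both bounds are $(1+O(\eta))E^*$. So we assume that the limit is positive.

Fix an integer $L\ge\alpha$. Put $\gamma=\alpha$ if $m>n$, and $\gamma=2L-\alpha$ if $m<n$. Let $\delta=\gamma-\alpha$. With $x=|\sin(\theta/2)|$, even rational functions of $x$ become rational functions of $\cos\theta$ of half the degrees. The Fourier coefficients of $F=x^\gamma$ are
$$\hat F(l)=c_\gamma\int_0^1t^{l-1-\gamma/2}(1-t)^\gamma dt,\qquad c_\gamma=-\frac{\sin(\pi\gamma/2)}{2^\gamma\pi},\quad l>\gamma/2 .$$
Fix $\tau\neq0$ and put
$$k=\left[\frac{|m-n|}2\right],\qquad\Lambda=\pi\sqrt{\alpha N}-\tau-\alpha\log\left(2\psi(\kappa_0)\sqrt{1+\kappa_0^2}\right).$$

We apply Theorem 4 with $k-1-\gamma/2$ in place of $k$. Then $\kappa\sim\kappa_0$, and the part of the Fourier series of $F$ with $l\geq k$ is $c_\gamma z^k\Phi(z)$. Replacing $\Phi$ by $\Phi_\pm$, we get rational functions $R_\pm$ of $\cos\theta$, of type $(n_\pm+k,n_\pm)$, such that
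$$F-R_\pm=\Re(e^{ik\theta}\,2c_\gamma D_\pm),\qquad n_\pm=\frac N2-\frac{\tau\Lambda}{\pi^2\alpha}+o(\Lambda).\tag{26}$$
Put
$$E=2|c_\gamma|\mathcal E=4|\sin(\pi\alpha/2)|\,x_0^\alpha\sim e^\tau E^* .$$

Let $\tau>0$. If $m>n$, then $R_+$ has type $(m,n)$ in $x$, and by (i) its error is at most $(1+o(1))E$.

If $m<n$, put $x_1=E^{1/\alpha}\asymp x_0$. Let $\varepsilon\to0$ be the factor $o(1)$ in the second part of (i), and put $R=R_++\varepsilon E(x_0+x_1)^\delta$. The function $x^{2L}/R$ has type $(m,n)$ in $x$. For $x\le x_1$ we have $R\ge x^\gamma$, so
$$0\le x^{2L}/R\le x^\alpha\le E .$$
For $x\ge x_1$ we have $|R-x^\gamma|\le(1+o(1))Ex^\delta$, with $o(1)$ in place of $1+o(1)$ when $x\le\Lambda x_0$. Hence $R\sim x^\gamma$ uniformly in this range, and $|x^{2L}/R-x^\alpha|\le(1+o(1))E$. In both cases $E_{m,n}\le(1+o(1))e^\tau E^*$.

Let $\tau<0$, and suppose that $E_{m,n}\le e^\tau E$ along a subsequence. The best approximant $\tilde R$ is unique, hence even. Put $R=\tilde R$ if $m>n$, and $R=x^{2L}/\tilde R$ if $m<n$. As a function of $\cos\theta$, $R$ has type $(n'+k,n')$ with $n'=[N/2]+L+1$. It satisfies
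$$|F-R|\le(e^\tau+o(1))Ex^\delta,\qquad x\ge\Lambda x_0 .$$
We apply the Lemma with
$$S=\{0\},\quad\Pi=x,\quad Y=R-R_-,\quad X=2c_\gamma D_-,\quad d=n'+n_- .$$
In (b) we use one interval, which starts at $x=\Lambda x_0$. It ends at $x=K\beta$ if $\beta\to0$, and at $y=K$ otherwise. Since $b\asymp\beta$, properties (ii) and (iii) give (a) and (b) with $Z=2n_-$. Thus $N/2\ge n_--o(\Lambda)$, contrary to (26). Letting $\tau\to0$ completes the proof. ∎

*Proof of Theorem 3.* We show that $\mu_n$ and $\mu_n^*$ are the errors of best uniform approximation of $|x|^\alpha$ on $\mathbf R$ by the functions $g/q$ and $q/g$, respectively. Here $q$ is a real polynomial of degree at most $n$, and $g$ is a real entire function of exponential type at most one. The argument follows Bernstein's for $\mu_0$.

The numbers $m^\alpha E_{m,n}$ and $m^\alpha E_{n,m}$ are the errors of approximation on $[-m,m]$. They are bounded, since $E_{m,0}(|x|^\alpha)=O(m^{-\alpha})$ by [2] and $E_{0,m}(|x|^\alpha)=O(m^{-\alpha})$ by [8].

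Take best approximants $p_m/q_m$, or $q_m/p_m$, on $[-m,m]$, along a subsequence on which the error tends to its lower limit. We may normalize them so that $q_m\to q\not\equiv0$. For suitable constants $d$ and $L\in\mathbf N$, we have $|p_m(x)|\le C|x|^L$ on the set $\{x\in\mathbf R:d\le|x|\le m\}$. If $G_m$ is the Green function of the complement of this set, then
$$|p_m(z)|\le C|z|^L\exp\left(mG_m(z,\infty)+LG_m(z,0)\right).$$
Here $G_m(z,0)$ decreases with $m$, and $mG_m(z,\infty)\to|\Im\sqrt{z^2-d^2}|$ locally uniformly. So a subsequence of $p_m$ converges to an entire function $g$ of type at most one, which is not identically zero. The error of $g/q$, or of $q/g$, on $\mathbf R$ does not exceed the lower limit. This error is positive, because $|x|^\alpha$ is not meromorphic.

Conversely, suppose that $g/q$ or $q/g$ has finite error, and cancel the common real zeros. Then the denominator has modulus at least $c(1+|x|)^{-\alpha}$ on $\mathbf R$. By the Phragmén–Lindelöf theorem, $|g(z)|\le C(1+|z|)^Le^{|\Im z|}$. For fixed $s<1$ and $\rho>1$, the Chebyshev series of $g$ on $[-sm,sm]$, truncated at degree $m$, therefore has error
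$$O\!\left(m^L\rho^{-m}e^{sm(\rho-1/\rho)/2}\right).$$
This is exponentially small when $\rho$ is close to $1$. Replace $g$ by the truncated series, let $m\to\infty$, and then let $s\to1$. We see that the upper limit does not exceed the error of the given function on $\mathbf R$. Thus both limits exist.

Finally, (3) is uniform and $\psi(\kappa)\sim1/(e\kappa)$ as $\kappa\to\infty$. Applying (3) with $m$ growing sufficiently fast in terms of $n$, we obtain the asymptotics of $\mu_n$ and $\mu_n^*$. ∎
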